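\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathsf A}
\newcommand{\w}{\mathsf w}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\HS}{\mathrm{HS}}

\title{A zero theorem for frames and Milman's conjecture on round sections of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a zero theorem for polynomial maps and apply it to
$O(k)$-equivariant test maps on $k$-frames. Let $n(d,k)$ be the least $n$
such that every form of even degree $d$ on $\R^n$ is proportional to
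$|y|^d$ on some $k$-dimensional subspace. Milman conjectured in 1988 that
a dimension of order $k^d$ suffices. Dol'nikov and Karasev showed that
$n(d,k)$ is finite, by a method that gives no explicit bound.

We prove Milman's conjecture and determine the true exponent:
$n(d,k)=k^{d-1+o(1)}$ for every fixed even $d$. More generally, forms of
bounded degrees $d_1,\ldots,d_m$ are simultaneously round on a
$k$-dimensional subspace in dimension $(k+\sum_jk^{d_j-1})^{1+o(1)}$.
This matches the lower bound given by counting parameters, up to the
$o(1)$ in the exponent.
\end{abstract}

\section{Introduction}

\subsection{Overview}

A form on $\R^n$ is \emph{round} on a subspace if it is constant on the
unit sphere of that subspace. Theorem~\ref{thm:main} gives nearly optimal
bounds on the dimension in which round subspaces exist.

Our setting resembles that of Musin's work on orthogonal mass partitions~\cite{Mus}.
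He studies test maps on orthonormal frames, enlarges the symmetry group
from sign changes to signed permutations, and obtains a criterion for
zeros with a separate budget for each vector of the frame. For forms of
odd degree his criterion applies as it stands
(Proposition~\ref{prop:odd}). For even degree our group is
all of $O(k)$, and we also count equations per frame vector
(Lemma~\ref{lem:lift}). The Euler class, however, has to be replaced. Its
role is taken by Theorem~\ref{thm:zero}, whose proof uses Gaussian
polynomials and Brouwer's theorem, not cohomology.

Theorem~\ref{thm:zero} is proved in Section~2. Section~3 constructs the
systems of equations to which it applies. Section~4 contains the proof of
Theorem~\ref{thm:main}.

\subsection{Zero theorems for frames}

Let $Q_2=\prod_{i<j}(a_i+a_j)$, and let $R\in\mathbb F_2[a_1,\ldots,a_k]$
be symmetric. Musin's Schur--Vandermonde lemma~\cite[Section~2]{Mus} says
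that the characteristic class $R(\gamma_k)$ of the tautological bundle
over $\operatorname{Gr}_k(\R^n)$ is nonzero if and only if
$Q_2R\notin(a_1^n,a_2^{n-1},\ldots,a_k^{n-k+1})$. The following
consequence is an odd-degree analogue of our result; see \cite{Bir,DM,DK} for earlier
statements of this kind.

\begin{prop}\label{prop:odd}
If $d$ is odd and $n\ge k+\binom{k+d-2}{d-1}$, then every form of degree
$d$ on $\R^n$ vanishes on a $k$-dimensional subspace.
\end{prop}

\begin{proof}
The form is a section of $\Sym^d\gamma_k$, whose top Stiefel--Whitney
class is given by $R=\prod_{|\alpha|=d}\sum_i\alpha_ia_i$. No factor is
zero, since $d$ is odd. The variable $a_i$ occurs in at most
$\binom{k+d-2}{d-1}\le n-k$ factors. So its exponent in the
lexicographically leading monomial of $Q_2R$ is at most $n-i$.
\end{proof}

Thus there are about $k^d$ equations, but each frame vector pays only for
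the $k^{d-1}$ equations in which it occurs. For even $d$ some factors of
$R$ vanish. In fact the statement for arbitrary continuous sections is
then false in general, however large $n$ is \cite{BIT,DK}. We need a
criterion that uses the polynomial nature of the test map.

A \emph{graded space} is a finite-dimensional Euclidean space
$E=E_1\oplus\cdots\oplus E_d$, with orthogonal summands. Vectors and
coordinates in $E_a$ have \emph{weight} $a$, and $\w$ is the operator
equal to $a$ on $E_a$. Orthonormal bases are always homogeneous.
Polynomials carry the inner product $\langle p,q\rangle=(p(\partial)q)(0)$,
for which $p(\partial)$ is adjoint to multiplication by $p$. A polynomial
map $\Psi:E\to W$ is \emph{graded} if each coordinate $\Psi_j$ is weighted
homogeneous of the weight $e_j$ of the $j$th basis vector of $W$.

Splitting the indices of a tensor into two nonempty sets turns it into a
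matrix, called a \emph{flattening}. For a polynomial map $\Psi:E\to W$ let
$\|\Psi\|_\flat$ be the largest operator norm of a flattening of one of
the tensors $\nabla^r\Psi(0)\in W\otimes E^{\otimes r}$, $r\ge1$. A
flattening is \emph{mixed} if both sets contain an $E$-index.

For a random vector $X$ in $E$ with finite moments, the \emph{Appell
operator} $\A_X$ on polynomials is defined by the formal identity
\[
 \A_Xe^{\langle t,\cdot\rangle}
 =e^{\langle t,\cdot\rangle}/\E e^{\langle t,X\rangle}.
\]
It has the form $1+\sum_{\alpha\ne0}a_\alpha\partial^\alpha$, where
$a_\alpha$ is a polynomial in the moments of $X$ of order at most
$|\alpha|$. Also $\E(\A_Xp)(X)=p(0)$, and
$\A_X(p\circ l)=(\A_{lX}p)\circ l$ for linear maps $l$.

\begin{thm}\label{thm:zero}
Fix $d,q,C_0$; implied constants depend only on these. Let $\delta>0$ be
sufficiently small, and let $E,W$ be graded spaces of dimension at most
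$M=\delta^{-q}$. To every pair of graded maps $\Psi,\Psi':E\to W$ one can
assign a random vector $X$ in $E$ with the following properties. Its
moments depend continuously on the pair, and its law is natural under
graded isometries. Suppose that
\begin{enumerate}
\item[\rm(a)] $\Psi_j(\partial)\Psi_l$ equals $1$ for $j=l$ and $0$ for $j\ne l$;
\item[\rm(b)] the mixed flattenings of $\Psi$ have norm at most
$C_0\delta$, and $\|\Psi'\|_\flat\le C_0\delta$.
\end{enumerate}
Then $\E|\langle X,\ell\rangle|^d=O(1)$ for all unit vectors $\ell$, and
the map $\A_X(\Psi+\Psi')$ has a zero $X_*$ with $|X_*|\le M$. Given a unit
vector $\ell\in E_1$ with $|\nabla\Psi(0)\ell|\le C_0\delta$, the zero can
be chosen with $|\langle X_*,\ell\rangle|\ge1/4$.
\end{thm}

\subsection{Dvoretzky-type theorems for polynomials}

Dvoretzky's theorem provides almost Euclidean sections of convex bodies.
For recent progress on the dependence on the error, see Klartag and
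Moshe~\cite{KM}. For polynomials one can ask for exactly round sections.
The following statement, known as the Gromov--Milman
conjecture~\cite{Mil}, was proved by Dol'nikov and Karasev.

\medskip
\noindent{\bf Theorem} \cite{DK}. {\em For every even $d$ and every $k$
there is a least integer $n(d,k)$ such that each form of degree $d$ on
$\R^n$, $n\ge n(d,k)$, is round on a $k$-dimensional subspace.}
\medskip

Milman also conjectured that $n(d,k)$ is of order $k^d$; see the remarks
after Theorem~1 in~\cite{DK}. One has $n(2,k)=2k-1$. Good bounds are known
for $k=2$, by work of Gromov, Milman and Makeev, and for sums of $d$th
powers of coordinates; references are in~\cite{DK}. The general proof
in~\cite{DK} rests on a Borsuk--Ulam theorem for $2$-groups obtained from
the Segal conjecture, and it yields no estimate. We have found no explicit
bound for general $d$ and $k$ in the literature.

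\subsection{Round subspaces}

\begin{thm}\label{thm:main}
For every $d\ge2$ and $\varepsilon>0$ there is a constant $C$ with the
following property. Let $f_1,\ldots,f_m$ be forms on $\R^n$ of degrees
$1\le d_j\le d$. If
\[
 n\ge C\Bigl(k+\sum_{j=1}^mk^{d_j-1}\Bigr)^{1+\varepsilon},
\]
then all the $f_j$ are round on a common $k$-dimensional subspace.
\end{thm}

Together with the lower bound of Lemma~\ref{lem:lower}, this gives:

\begin{cor}\label{cor:milman}
For even $d$, $k\ge2$ and $\varepsilon>0$,
\[
 \frac{k^{d-1}}{2\,d!}\le n(d,k)\le C(d,\varepsilon)\,k^{d-1+\varepsilon}.
\]
In particular $n(d,k)=O_d(k^d)$, and
$\log n(d,k)/\log k\to d-1$ as $k\to\infty$.
\end{cor}

So the dimension proposed by Milman suffices, and the true order is
smaller by almost a factor of $k$. We do not know whether the factor
$k^\varepsilon$ can be removed.

\medskip

Several tools are borrowed. Regularizing a system by adjoining auxiliary
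forms goes back to Schmidt~\cite{Sch} and is central in~\cite{AH}; a
version for Gaussian polynomials is due to De and Servedio~\cite{DS}. We
carry it out with a determinantal potential, in the spirit of Lewis's
change of density~\cite{Lew}. Lemma~\ref{lem:network} is a variant of an
estimate of Mingo and Speicher~\cite{MS}, and the diagram expansion of
Appell polynomials is that of Giraitis and Surgailis~\cite{GS}.

\section{The Gaussian zero theorem}

A \emph{network} is a loopless multigraph with two special vertices $s,t$
and a tensor at each other vertex, whose indices correspond to the
incident edges. Contraction gives an operator from the indices at $s$ to
those at $t$. An ordering of the vertices is \emph{admissible} if $s$ is
first, $t$ is last, and every other vertex has both an earlier and a later
neighbor. Such an ordering splits the indices at each vertex into two
sets, and so selects a flattening there.

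\begin{lemma}\label{lem:network}
For every admissible ordering, the norm of the operator is at most the
product of the norms of the selected flattenings. An admissible ordering
exists if the graph becomes $2$-connected when an edge $st$ is added.
\end{lemma}

\begin{proof}
The operator is the composition, in the given order, of the selected
flattenings tensored with identities. The second assertion is the
$st$-numbering theorem~\cite{LEC}.
\end{proof}

Let $(\gamma,\gamma')$ be a standard Gaussian vector in $E\oplus W$. For a
polynomial $p(u,u')$ on $E\oplus W$ let ${:}p{:}$ be its Wick ordering,
evaluated at $(\gamma,\gamma')$. We call $p$ the \emph{symbol} of
${:}p{:}$. Recall from~\cite{Jan} that $\E({:}p{:})^2=\|p\|^2$, that all
moments of ${:}p{:}$ are controlled by $\|p\|$ and $\deg p$, and that the
symbol of a product is the sum over all ways of contracting some pairs of
indices belonging to different factors.

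For a polynomial map $\lambda:E\oplus W\to W$ with $\lambda(0)=0$, put
\[
 X_\lambda={:}\,u+\w\sum_j\lambda_j(u,u')\nabla\Psi_j(u)\,{:}\,.
\]
Let $R(\lambda)$ be the symbol of $(\A_{X_\lambda}(\Psi+\Psi'))(X_\lambda)$.
It has no constant term. Define $\mathcal E$ by
\[
 R(\lambda)=\Psi(u)+\w\lambda+\mathcal E(\lambda).
\]

\begin{lemma}\label{lem:linear}
Assume {\rm(a)} and {\rm(b)}. If $\lambda,\tilde\lambda$ have degree
$O(1)$ and $\flat$-norm $O(1)$, then
\[
 \|\mathcal E(\lambda)\|_\flat=O(\delta),\qquad
 \|\mathcal E(\lambda)-\mathcal E(\tilde\lambda)\|_\flat
 =O(\delta)\,\|\lambda-\tilde\lambda\|_\flat .
\]
\end{lemma}

\begin{proof}
\noindent{\bf Step 1: Diagrams.}
By the product formula, $R(\lambda)$ is a sum of $O(1)$ diagrams. A diagram
has a \emph{root}, carrying a Taylor tensor of $\Psi$ or $\Psi'$, whose
$W$-index is the output. Each $E$-index of the root is either a
\emph{bare} Gaussian leg or is joined to a \emph{branch}. A branch consists
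of a \emph{middle vertex}, carrying a Taylor tensor of $\Psi$, and a
$\lambda$-vertex joined to it along the $W$-index. The remaining indices
of these two vertices are Gaussian legs. Some Gaussian legs are paired,
never two in one branch. The others are \emph{free}.

The pairings group the bare legs and branches into clusters. In the
expansion of $e^{\langle t,X\rangle}$, the clusters without free legs
factor out as $\E e^{\langle t,X\rangle}$. Hence the effect of $\A_X$ is
to keep exactly the diagrams in which \emph{every cluster has a free leg}.
In particular, no two bare legs are paired.

To estimate a flattening of a diagram, attach the output to $s$ and each
free leg to $s$ or $t$, at least one of them to $t$. After adding the edge
$st$ the graph is $2$-connected. Indeed, if the root is deleted, every
cluster remains attached to $s$ or $t$. If a middle vertex is deleted, its
$\lambda$-vertex remains attached by a Gaussian leg, since $\lambda(0)=0$.
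All other deletions leave every diagram vertex connected to the root.

By (a) and (b), $\|\Psi\|_\flat=O(1)$. Lemma~\ref{lem:network} therefore
bounds each diagram by $O(1)$ times the product of the norms at its
$\lambda$-vertices. We gain a factor $\delta$ if the root carries $\Psi'$,
or if some admissible ordering selects a mixed flattening at the root or
at a middle vertex. From now on the root carries $\Psi$. The diagrams
without branches sum to $\Psi(u)$.

\medskip
\noindent{\bf Step 2: Cancellation.}
Call a diagram \emph{special} if one of the following holds:
\begin{enumerate}
\item[(i)] all $E$-indices of the root are joined to one middle vertex;
\item[(ii)] all $E$-indices of some middle vertex are joined to the root.
\end{enumerate}
By Euler's identity, the diagrams of type (i) contribute to the $l$th
coordinate
\[
 \sum_j\lambda_j\sum_i\w_i(\partial_i\Psi_l)(\partial)\,\partial_i\Psi_j
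 =e_l\sum_j\lambda_j\,\Psi_l(\partial)\Psi_j=e_l\lambda_l .
\]
For the other special diagrams, number the branches and consider the first
middle vertex as in (ii). Sum over its degree and over the bare legs paired
with it, keeping the rest of the diagram fixed. This does not affect the
condition on clusters. By the same identity, it replaces $\Psi_l$ at the
root by $e_j\Psi_j(\partial)\Psi_l$, which is constant. The root still has
another $E$-index, because (i) fails, so the sum is zero. Thus the special
diagrams add up to $\w\lambda$.

\medskip
\noindent{\bf Step 3: The remaining diagrams.}
Take a nonspecial diagram with at least one branch, and an admissible
ordering. Suppose that no mixed flattening is selected at the root or at a
middle vertex. The output goes to $s$, so all $E$-indices of the root go
to later vertices. Every middle vertex is adjacent to the root. Hence all
its $E$-indices go to earlier vertices, and its $\lambda$-vertex is later.

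Let $v$ be the first middle vertex. Only $s$ and the root precede it. As
(ii) fails, some $E$-index of $v$ goes to $s$. Interchange $v$ and the
root. As (i) fails, the root still has a later neighbor. So the new
ordering is admissible, and it is mixed at $v$.

Every diagram contributing to $\mathcal E$ thus gains a factor $\delta$.
Both estimates follow, since a diagram is multilinear in its
$\lambda$-vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Let $c=c(d)$ be a large constant, specified below. Put $\sigma=M^{-c-4}$
and fix $r=O(1)$ with $\delta^r\le\sigma M^{-2}$. Define $\lambda_0=0$,
\[
 \lambda_{i+1}=\w^{-1}\bigl(\sigma u'-\Psi(u)-\mathcal E(\lambda_i)\bigr),
 \qquad X=X_{\lambda_r}.
\]
(Here the subscript counts iterations.) The construction is polynomial in
$\Psi,\Psi'$ and natural under graded isometries.

Assume (a) and (b). By Lemma~\ref{lem:linear}, the iterates have degree and
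norm $O(1)$, and $\|\lambda_{i+1}-\lambda_i\|_\flat=O(\delta^i)$. So, with
$P=\A_X(\Psi+\Psi')$,
\begin{equation}\label{eq:rho}\tag{2.1}
 P(X)=\sigma\gamma'+\rho(\gamma,\gamma'),
\end{equation}
where the symbol of $\rho$ has $\flat$-norm $O(\delta^r)$ and no constant
term. The same lemma shows that $\lambda_r$ is within $O(\sigma)$ of the
corresponding iterate for $\sigma=0$, which does not involve $u'$.

For a homogeneous unit vector $\ell$,
\begin{equation}\label{eq:coord}\tag{2.2}
 \E\langle X_\lambda-\gamma,\ell\rangle^2
 =O(1)\,\|\lambda\|_\flat^2\sum_j\|\partial_\ell\Psi_j\|^2
 =O(1)\,\|\lambda\|_\flat^2\bigl(|\nabla\Psi(0)\ell|^2+\delta^2\bigr).
\end{equation}
This gives the bound on the moments. The coefficients of $\A_X$ of order
at most $d$ are therefore $O(1)$. Hence $\|\nabla^2P\|\le M^c$ on the ball
of radius $M$, for a suitable $c$ depending only on $d$.

The vector $X_\lambda-\gamma$ is linear in $\lambda$, so \eqref{eq:coord}
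also gives $\E\|\partial_{\gamma'}X\|_\HS^2=O(M\sigma^2)$. Moreover
$\E|\rho|^2+\E\|\partial_{\gamma'}\rho\|_\HS^2=O(M\delta^{2r})$. By
Markov's inequality, with probability $1-O(1/M)$,
\[
 |X|\le M/2,\quad |P(X)|\le\sigma M,\quad
 \|\partial_{\gamma'}X\|\le\sigma M,\quad
 \|\partial_{\gamma'}\rho\|\le\sigma/2 .
\]
For $\ell$ as in the theorem, \eqref{eq:coord} shows that
$|\langle X,\ell\rangle|\ge1/2$ with probability at least $1/4$. Fix an
outcome with all these properties.

Differentiating \eqref{eq:rho} in $\gamma'$, we see that $\nabla P(X)$ has
a right inverse $\mathcal R$ of norm at most $2M$. For $|w|\le2\sigma M$,
\[
 |w-P(X+\mathcal Rw)|\le\sigma M+M^c(4\sigma M^2)^2\le2\sigma M .
\]
Brouwer's theorem gives $w$ with $P(X+\mathcal Rw)=0$. Take
$X_*=X+\mathcal Rw$.
\end{proof}

\section{Regular systems and their test maps}

In this section constants depend only on $d$, unless stated otherwise. The
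orthogonal projection onto a subspace $H$ is written $\Pi_H$.

\subsection{Test maps}

Let $V$ be a graded space, $S=S(V)$ its algebra of polynomials, and $S_e$
the part of weight $e$. A \emph{system} is a subspace
$H=H_1\oplus\cdots\oplus H_d$ with $H_e\subset S_e$. A weight-preserving
linear map $\Theta:H\to S$ is \emph{$(\kappa,C)$-spread} if
\[
 \sum_h\|p(\partial)\Theta h\|^2\le C\kappa^{a-e}\|p\|^2
 \qquad(p\in S_a,\ 0<a<e\le d),
\]
where $h$ runs over an orthonormal basis of $H_e$. Up to the constant, this
property is preserved by sums, by precomposition with bounded
weight-preserving maps, and by enlarging $V$.

The system $H$ is \emph{$\kappa$-regular} if the inclusion $H\to S$ is
$(\kappa,2)$-spread and $h'(\partial)h=0$ whenever $h'\in H_a$, $h\in H_e$
and $a<e$.

We pass to $k$-frames by putting
\[
 E=\bigoplus_aV_a\otimes\Sym^a\R^k,\qquad
 W=\bigoplus_eH_e\otimes\Sym^e\R^k,
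\]
with the inner products of the tensor powers. A point $X\in E$ defines a
polynomial map $x\mapsto X(x)=\sum_a\langle X_a,x^{\otimes a}\rangle$ from
$\R^k$ to $V$. Its weight-one part is linear, that is, a $k$-tuple of
vectors. The \emph{test map} $\Psi^\Theta:E\to W$ is defined by
\[
 \langle\Psi^\Theta(X),h\otimes x^{\otimes e}\rangle=(\Theta h)(X(x)),
 \qquad h\in H_e .
\]
It is graded and $O(k)$-equivariant. We write $\Psi^H$ when $\Theta$ is
the inclusion.

\begin{lemma}\label{lem:lift}
Let $\kappa\ge k\delta^{-2}$ with $\delta\le1$. If $H$ is $\kappa$-regular,
then $\Psi^H$ satisfies condition {\rm(a)} of Theorem~\ref{thm:zero}. If
$\Theta$ is $(\kappa,C)$-spread, then the mixed flattenings of
$\Psi^\Theta$ are $O(\sqrt C\delta)$ and the others are $O(\|\Theta\|)$.
\end{lemma}

\begin{proof}
Let $h'\in H_a$ and $h\in H_e$. Applying the differential operator that
corresponds to $h'(X(y))$ to the polynomial $h(X(x))$ gives
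$\langle x,y\rangle^a(h'(\partial)h)(X(x))$. This is zero for $a\ne e$ and
equals $\langle h'\otimes y^{\otimes e},h\otimes x^{\otimes e}\rangle$ for
$a=e$. This proves (a).

The component of $\nabla^r\Psi^\Theta(0)$ with input weights
$a_1+\cdots+a_r=e$ is a tensor product. One factor is the corresponding
component of $h\mapsto\nabla^r(\Theta h)(0)$. The other is the isometric
inclusion $\Sym^e\R^k\to\bigotimes_i\Sym^{a_i}\R^k$. In a mixed flattening,
let $a$ be the total weight on the side without the output, so $0<a<e$. The
first factor has norm $O(\sqrt C\kappa^{(a-e)/2})$. The second is a
compression of the identity tensor of $(\R^k)^{\otimes e}$ and has norm at
most $k^{(e-a)/2}$. In the unmixed flattening the two norms are
$O(\|\Theta\|)$ and $1$.
\end{proof}

\begin{lemma}\label{lem:gap}
Let $H$ be $\kappa$-regular with $\kappa$ sufficiently large, and let
$e\le d$. Let $(h_j)$ be an orthonormal basis of $\bigoplus_{a<e}H_a$, and
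$I^-=\sum_{a<e}H_aS_{e-a}$. Then
\[
 \|\Pi_{I^-}w\|^2\le2\sum_j\|h_j(\partial)w\|^2\qquad(w\in S_e).
\]
\end{lemma}

\begin{proof}
Put $y_j=h_j(\partial)w$. The Leibniz rule gives
\[
 \Bigl\|\sum_jh_jy_j\Bigr\|^2=\sum_{i,j,\alpha}\frac1{\alpha!}
 \bigl\langle(\partial^\alpha h_j)(\partial)y_i,\,
 (\partial^\alpha h_i)(\partial)y_j\bigr\rangle .
\]
The terms with $\alpha=0$ equal $\|h_i(\partial)h_j(\partial)w\|^2\ge0$.
Let $e_j$ be the weight of $h_j$. If $e_j\le e_i$, the terms with $\alpha$
of weight $e_j$ sum to
$\langle y_i,(h_j(\partial)h_i)(\partial)y_j\rangle$, which is $\|y_i\|^2$
for $i=j$ and zero otherwise. The case $e_i\le e_j$ is symmetric. By
Cauchy--Schwarz, the sum of the remaining terms has absolute value at most
\[
 {\sum_{i,j,\alpha}}'\frac{\|(\partial^\alpha h_j)(\partial)y_i\|^2}{\alpha!}
 ={\sum_{i,j,\beta}}'\frac{\|(\partial^\beta y_i)(\partial)h_j\|^2}{\beta!}
 =O(\kappa^{-1})\sum_i\|y_i\|^2 .
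\]
Here the primes restrict the weights of $\alpha$ and of $\partial^\beta y_i$
to lie strictly between $0$ and $e_j$. The equality holds because both
sides are sums of
$\langle\partial^\alpha h_j,\partial^\beta y_i\rangle^2/\alpha!\beta!$.

So the positive semidefinite operator $\mathcal L=\sum_jh_jh_j(\partial)$
on $S_e$ satisfies $\mathcal L^2\succeq\mathcal L/2$. Its range is $I^-$.
\end{proof}

\subsection{Adjoining variables}

Let $V_a^+$ be a space of new variables of weight $a$, isometric to $S_a$.
Put $V'=V\oplus\bigoplus_{a\le d}V_a^+$ and $S'=S(V')$. Then
$S'_e=S_e^-\oplus V_e^+$, where $S_e^-$ is spanned by the monomials that
contain no new variable of weight $e$.

Let $Z=(Z_1,\ldots,Z_d)$, where $Z_a\succeq0$ is an operator on $S_a$.
Define a homomorphism $\pi:S'\to S$ to be the identity on $S$ and
$Z_a^{1/2}$ on $V_a^+$. Put
\[
 I_e=S'_e\cap\ker\pi,\qquad I_e^-=I_e\cap S_e^-,\qquad
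 H_e=I_e\ominus I_e^- .
\]
The system $H=H(Z)$ depends continuously on $Z$. Since $z-\pi z\in I_e$ for
$z\in V_e^+$, each such $z$ determines a unique element
$h_z\in H_e\cap(z+S_e^-)$, and every element of $H_e$ has this form.
Eliminating the new variables in order of weight gives
\begin{equation}\label{eq:gen}\tag{3.1}
 I_e^-=\sum_{a<e}H_aS'_{e-a}.
\end{equation}
The dimension of this space does not depend on $Z$. By \eqref{eq:gen},
$h'(\partial)h=0$ for $h'\in H_a$, $h\in H_e$, $a<e$.

Let $K_e$ and $K_e^-$ be the operators $\pi\pi^*$ on $S_e$ for the
restrictions of $\pi$ to $S'_e$ and to $S_e^-$. Then $K_e=K_e^-+Z_e$ and
$K_e^-\succeq1$. The usual formula for the projection onto a kernel gives
\begin{align}
 \|w-\Pi_{I_e}w\|^2&=\langle K_e^{-1}\pi w,\pi w\rangle
 &&(w\in S'_e),\tag{3.2}\label{eq:dist}\\
 \|\Pi_{H_e}w\|^2&=\langle((K_e^-)^{-1}-K_e^{-1})\pi w,\pi w\rangle
 &&(w\in S^-_e).\tag{3.3}\label{eq:proj}
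\end{align}
For $\kappa\ge1$ consider the potential
\[
 \Phi(Z)=\sum_{e=1}^d\kappa^e\bigl(\log\det K_e-\log\det K_e^-\bigr)\ge0,
\]
and let $\Gamma_a$ be its gradient with respect to $Z_a$.

\begin{lemma}\label{lem:grad}
For $p\in S'_a$ and $e>a$ put $\Lambda_e(p)=\sum_h\|p(\partial)h\|^2$, where
$h$ runs over an orthonormal basis of $H_e$. Then $\Lambda_e(p)$ depends
only on $\pi p$, and
\[
 \langle\Gamma_a\pi p,\pi p\rangle
 =\kappa^a\langle K_a^{-1}\pi p,\pi p\rangle-\sum_{e>a}\kappa^e\Lambda_e(p).
\]
\end{lemma}

\begin{proof}
Regard operators on $S_e$ as elements of the algebra $S\otimes S$. Summing
over an orthonormal basis of monomials, we find that $K_e$ is the part of
weight $(e,e)$ of $\exp(\sum_vv\otimes v+\sum_aZ_a)$, where $v$ runs over
the coordinates of $V$. Vary $Z_a$ in the direction $\pi p\otimes\pi p$.
Then $K_a^-$ does not change. For $e>a$, both $K_e$ and $K_e^-$ have
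derivative $\sum_y\pi(py)\otimes\pi(py)$, where $y$ runs over an
orthonormal basis of $S'_{e-a}$. By \eqref{eq:proj}, the $e$th term of
$\Phi$ has derivative
$-\kappa^e\sum_y\|\Pi_{H_e}(py)\|^2=-\kappa^e\Lambda_e(p)$.
\end{proof}

We take $Z=\Omega+Y$, where $\Omega\succeq0$ is prescribed and $Y$ lies in
the compact convex set
\[
 \mathcal Y_B=\{Y:\ Y_a\succeq0,\ \tr Y_a\le B^a\text{ for all }a\}.
\]
Call $Y$ \emph{stationary} if it minimizes the linear function
$Y'\mapsto\sum_a\tr(\Gamma_aY'_a)$ on $\mathcal Y_B$, where $\Gamma$ is
evaluated at $\Omega+Y$. Equivalently, $Y$ is the point of $\mathcal Y_B$
nearest to $Y-\Gamma$.

\begin{lemma}\label{lem:stat}
Fix $V$, $\kappa$ and a bound for $\|\Omega\|$. If $B$ is sufficiently
large in terms of these, then $H(\Omega+Y)$ is $\kappa$-regular for every
such $\Omega$ and every stationary $Y\in\mathcal Y_B$.
\end{lemma}

\begin{proof}
Here $C'$ denotes constants depending on the fixed data. Let $\tau_a\ge0$
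be least such that $\Gamma_a+\tau_a\succeq0$. Stationarity means that
$\tr(\Gamma_aY_a)=-\tau_aB^a$ for all $a$. We claim that
$\sum_a\tau_aB^a\to0$ uniformly as $B\to\infty$.

Otherwise this sum exceeds some $\eta>0$ for arbitrarily large $B$. All
the conditions are semialgebraic. So there is a semialgebraic curve
$B\mapsto(\Omega(B),Y(B))$ of such pairs, defined and smooth on a
half-line~\cite{BCR}. The function
\[
 B'\mapsto\tr\bigl(\Gamma_a(B)Y_a(B')\bigr)+\tau_a(B)B'^{\,a}
\]
is nonnegative and vanishes at $B'=B$. Hence
$\tr(\Gamma_a\dot Y_a)=-a\tau_aB^{a-1}$. Lemma~\ref{lem:grad} with
$p\in S_a$ shows that $\|\Gamma_a\|\le C'$. Therefore
\[
 \frac{d}{dB}\Phi(\Omega+Y)\le-\frac\eta B+C'\|\dot\Omega\| .
\]
A bounded semialgebraic curve has finite length. So $\Phi\to-\infty$,
contradicting $\Phi\ge0$. The claim follows.

Since $\|K_a\|\le C'B^a$, we have $\tau_a\|K_a\|\le1$ for large $B$. Now
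Lemma~\ref{lem:grad} and \eqref{eq:dist} give
$\sum_{e>a}\kappa^e\Lambda_e(p)\le(\kappa^a+\tau_a\|K_a\|)\|p\|^2
\le2\kappa^a\|p\|^2$.
\end{proof}

\subsection{Adding equations to a regular system}

Let $G$ be a system in $S$. Let $F:U\to S_0\oplus\cdots\oplus S_d$ be a
linear map from a Euclidean space, with components $F_e$. We think of its
values as polynomials that are to be made constant, and put
\[
 |F|_\kappa=\sum_{e\ge1}\kappa^e\rk F_e .
\]
For a large number $T$ let
\begin{equation}\label{eq:Omega}\tag{3.4}
 \Omega_e=T(\Pi_{G_e}+F_eF_e^*),\qquad H=H(\Omega+Y).
\end{equation}
Since $K_e\succeq\Omega_e$, formula \eqref{eq:dist} gives, for every
$Y\succeq0$,
\begin{equation}\label{eq:near}\tag{3.5}
 \|g-\Pi_{I_e}g\|\le T^{-1/2}\|g\|\quad(g\in G_e),\qquad
 \|F_e\xi-\Pi_{I_e}F_e\xi\|\le T^{-1/2}|\xi| .
\end{equation}
The numbers
\[
 b_e=\tr\bigl(\Pi_{G_e}(1-\Pi_{H_e})\bigr),\qquad
 m_e=\tr\bigl(\Pi_{H_e}(\Pi_{S_e^-}-\Pi_{G_e})\bigr)
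\]
measure how many equations of $G$ are disturbed and how many new ones
appear. The next lemma bounds them independently of the size of $G$.

\begin{lemma}\label{lem:stable}
Let $\delta$ be sufficiently small, $\kappa\ge\delta^{-2}$ and
$T\ge\delta^{-2}\sum_e\kappa^e\dim S_e$. Suppose that $G$ is
$\kappa\delta^{-2}$-regular, $Y$ is stationary, and $H$ is
$\kappa$-regular. Then
\[
 \sum_e\kappa^em_e=O(|F|_\kappa+1),\qquad
 \sum_e\kappa^eb_e=O\bigl(\delta^2(|F|_\kappa+1)\bigr).
\]
\end{lemma}

\begin{proof}
Put $y_e=\tr(K_e^{-1}Y_e)$. By \eqref{eq:proj},
\[
 \tr(\Pi_{H_e}\Pi_{S_e^-})=\tr(K_e^{-1}Z_e)\le y_e+\dim G_e+\rk F_e,
\]
because $\tr(K^{-1}A)\le\rk A$ when $0\preceq A\preceq K$. Hence
$m_e\le y_e+\rk F_e+b_e$.

Stationarity gives $\tr(\Gamma_aY_a)\le0$. Also
$Y_a\preceq Z_a=\sum_z\pi z\otimes\pi z$, where $z$ runs over an
orthonormal basis of $V_a^+$. So Lemma~\ref{lem:grad} gives
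\[
 \kappa^ay_a\le\sum_{e>a}\kappa^e\sum_z\Lambda_e(z)\le d\sum_{e>a}\kappa^em_e .
\]
The last inequality holds because monomials of weight $e$ that contain
such a $z$ lie in $S_e^-\ominus G_e$. Downward induction on the weight now
yields
\begin{equation}\label{eq:m}\tag{3.6}
 \sum_e\kappa^em_e=O\Bigl(|F|_\kappa+\sum_e\kappa^eb_e\Bigr).
\end{equation}

For $h\in H_a$, $g\in G_e$ and $a<e$, we have
$h(\partial)g=h^\circ(\partial)g$ with $h^\circ=(\Pi_{S_a}-\Pi_{G_a})h$. The
sum of $\|h^\circ\|^2$ over an orthonormal basis of $H_a$ is at most $m_a$.
By \eqref{eq:near}, \eqref{eq:gen}, Lemma~\ref{lem:gap} for $H$, and the
regularity of $G$,
\[
 b_e\le\frac{\dim G_e}T+\tr(\Pi_{G_e}\Pi_{I_e^-})
 \le\frac{\dim G_e}T+4\sum_{a<e}(\kappa\delta^{-2})^{a-e}m_a .
\]
Thus $\sum_e\kappa^eb_e\le\delta^2+4d\delta^2\sum_a\kappa^am_a$. Combine
this with \eqref{eq:m}.
\end{proof}

\section{Proof of the theorem on round subspaces}

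\subsection{Lower bound}

\begin{lemma}\label{lem:lower}
Let $k\ge2$. If all $m$-tuples of forms of degrees $d_1,\ldots,d_m\ge1$ on
$\R^n$ have a common round $k$-dimensional subspace, then
$n\ge k+\sum_jk^{d_j-1}/(2\,d_j!)$.
\end{lemma}

\begin{proof}
Being round on a fixed subspace imposes at least
$\binom{k+d_j-1}{d_j}-1\ge k^{d_j}/(2\,d_j!)$ independent linear conditions
on the $j$th form. By Sard's theorem, the total number of conditions
cannot exceed $\dim\operatorname{Gr}_k(\R^n)=k(n-k)$.
\end{proof}

\subsection{Upper bound: a sequence of systems}

Theorem~\ref{thm:zero} solves a regular system only after lower-order
terms have been added to its equations. These terms leave an error of
lower weight. We put the error into the next system, and show that the
error is constant after boundedly many stages.

Fix an integer $L\ge4d$ with $(6dL+6)/L^2\le\min(\varepsilon,1)$. From now
on implied constants depend only on $d$ and $L$. Let
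$N\ge k+\sum_jk^{d_j-1}$ be sufficiently large in terms of $d$ and $L$, and
put
\[
 \delta=N^{-3/L^2},\qquad \kappa_i=k\,\delta^{-2(L+1-i)}\quad(0\le i\le L).
\]
It suffices to prove Theorem~\ref{thm:main} for
$n=\lceil N\delta^{-2dL-2}\rceil\le2N^{1+\varepsilon}$.

Let $V^0=\R^n$, in weight one, and $V^i=(V^{i-1})'$ for $1\le i\le L$. All
these spaces have dimension $N^{O(1)}$. Choose $q=O(1)$ such that
$M=\delta^{-q}$ bounds the dimensions of the spaces $E$ and $W$ of
Section~3.1 for every system on $V^L$.

Fix a tolerance $\eta_0\in(0,1)$. We construct, for $0\le i\le L$,
\begin{itemize}
\item a system $H^i$ in $S(V^i)$;
\item a weight-preserving map $\Theta^i$ with
$\Theta^iH^i_e\subset\sum_{a<e}H^i_aS(V^i)_{e-a}$ and
$\|\Theta^i\|=O(\delta)$;
\item a linear map $F^i:U^i\to\bigoplus_{e\le d}S(V^i)_e$ and a tolerance
$\eta_i$.
\end{itemize}
For $h\in H^i$ write $\hat h=h+\Theta^ih$. We start with $H^0=0$. The map
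$F^0$ sends the basis of $U^0=\R^{m+1}$ to $f_1,\ldots,f_m,|y|^2$, so that
\begin{equation}\label{eq:F0}\tag{4.1}
 |F^0|_{\kappa_1}\le kN\delta^{-2dL}.
\end{equation}

The maps and systems will depend continuously on the following parameters,
which range over compact convex sets:
\begin{itemize}
\item an operator $\A=1+\sum_{1\le|\alpha|\le d}a_\alpha\partial^\alpha$ on
$S(V^L)$, with $|a_\alpha|\le N$;
\item for each $i\ge1$, a point $Y^i\in\mathcal Y_{B_i}$;
\item for each $i\ge1$, a linear functional $c^i$ on
$\bigoplus_{e=1}^dS(V^i)_e$ of norm at most $\rho_0$.
\end{itemize}
Here $\rho_0$ is chosen so that $|(\A p)(v)|\le\rho_0-1$ for all allowed
$\A$, all $p$ of weight at most $d$ with $\|p\|\le2$, and all $v\in V^L$
with $|v|\le M$. Stage $i$ depends only on $\A$ and on $Y^j,c^j$ with
$j\le i$. We say that a point $v\in V^L$ \emph{solves stage $i$} if
$|v|\le M$ and
\[
 |(\A\hat h)(v)-c^i(h)|\le\eta_i\|h\|\qquad(h\in H^i).
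\]

\medskip
\noindent{\bf Construction of stage $i$.}
Write $V,G,\Theta,F,U$ for the data of stage $i-1$, and put
$\kappa=\kappa_i$. Define $H=H^i$ by \eqref{eq:Omega} with $Y=Y^i$. The
numbers $T$ and $B_i$ are chosen below. Let $I=\bigoplus_{e=1}^dI_e$ and
$I^-=\bigoplus_{e=1}^dI_e^-$.

We keep the old form of the equations of $G$ that are only slightly
disturbed. Let $Q$ be the operator $\Pi_G\Pi_H$ on $G$. Let
$\psi:[0,1]\to[0,1]$ be continuous, zero on $[0,1-2\delta^2]$ and one on
$[1-\delta^2,1]$. Put
\[
 \Delta g=\Pi_{I^-}\hat g\quad(g\in G),\qquad
 J=\psi(Q)Q^{-1}\Pi_G:H\to G,\qquad \Theta^i=\Delta J,
\]
where $\psi(t)/t$ is understood to be zero near $0$. Then $\|J\|\le2$. For
$g$ in the range of $J$ we have
$\|\Pi_{I^-}g\|^2\le\langle(1-Q)g,g\rangle\le2\delta^2\|g\|^2$. Hence
$\|\Theta^i\|\le2\|\Theta\|+3\delta$. By \eqref{eq:gen}, $\Theta^i$ has the
required range.

The polynomial $\A\hat h_z-c^i(h_z)$ equals $z$ plus a polynomial in the
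variables of $V$ and the new variables of smaller weight. So there is a
unique homomorphism $\tilde\pi:S'\to S$ that is the identity on $S$ and
kills all these polynomials. Since $\hat h_z\in I$, induction on the weight
shows that $\tilde\pi-\pi$ lowers weight. The operator $\A-1$ also lowers
weight. Therefore
\begin{equation}\label{eq:lower}\tag{4.4}
 \tilde\pi(I_e)\ \text{ and }\ \tilde\pi(\A I_e)\ \text{ lie in }
 S_0\oplus\cdots\oplus S_{e-1}.
\end{equation}
Finally let $U^i=U\oplus\bigoplus_{e=1}^dS_e$. For $(\xi,s)\in U^i$ and
$g=\Pi_Gs$, define
\[
 F^i(\xi,s)=F_0\xi+c^i(\Pi_Hg)
 +\tilde\pi\bigl(\Pi_IF\xi+\A\Delta(1-\psi(Q))g\bigr).
\]

\begin{lemma}\label{lem:stage}
The numbers $T$, $B_i$ and $\eta_i\le\eta_{i-1}/2$ can be chosen,
independently of the parameters, so that the following hold.
\begin{enumerate}
\item[\rm(i)] If $v$ solves stage $i$, then for $g=\Pi_Gs$,
\[
 \bigl|F^i(\xi,s)(v)-(F\xi+\A\hat g)(v)\bigr|\le\tfrac12\eta_{i-1}|(\xi,s)| .
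\]
\item[\rm(ii)] If $Y^1,\ldots,Y^i$ are stationary, then $H^i$ is
$\kappa_i$-regular, $\Theta^i$ is $(\kappa_i,O(1))$-spread, and
\begin{gather*}
 |F^i|_{\kappa_i}=O\bigl((|F^{i-1}|_{\kappa_i}+1)/\kappa_i\bigr),\\
 \|\Pi_{H^i}\Pi_{V^0}\|_\HS\le\|\Pi_{H^{i-1}}\Pi_{V^0}\|_\HS
 +O\bigl((|F^{i-1}|_{\kappa_i}+1)/\kappa_i\bigr)^{1/2}.
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
Write $o(1)$ for a linear map that tends to zero as $T\to\infty$, uniformly
in $Y^i\succeq0$ and in the other parameters.

The space $\sum_{a<e}G_aS_{e-a}$ has constant dimension. By compactness,
for a unit vector $g\in G_e$ we can write $\Theta g=\sum_jg_jy_j$, where
the $g_j$ form an orthonormal basis of $\bigoplus_{a<e}G_a$ and the $y_j$
are bounded uniformly in the earlier parameters. By \eqref{eq:near},
$\Theta g$ is then within $o(1)$ of $I^-$, and $g$ is within $o(1)$ of
$I=H\oplus I^-$. Hence
\begin{equation}\label{eq:split}\tag{4.5}
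 \hat g=\Pi_Hg+\Delta g+o(1).
\end{equation}
For $h=\Pi_Hg$ we have $Jh=\psi(Q)g$. Therefore
\[
 \hat g=\hat h+\Delta(1-\psi(Q))g+o(1),\qquad
 F\xi=F_0\xi+\Pi_IF\xi+o(1).
\]
Choose $T$ as in Lemma~\ref{lem:stable}, and so large that these errors
contribute at most $\frac14\eta_{i-1}|(\xi,s)|$ to the value of
$F\xi+\A\hat g$ on the ball $|v|\le M$. We also require the error in
\eqref{eq:split}, composed with $J$, to be $(\kappa,1)$-spread. Now
$\Omega$ is bounded, and we choose $B_i$ by Lemma~\ref{lem:stat}.

If $(\A\hat h)(v)=c^i(h)$ holds exactly for all $h\in H$, then
$p(v)=(\tilde\pi p)(v)$ for all $p\in S'$. In this case (i) holds with
$\frac14$ in place of $\frac12$. The parameters and $v$ range over a
compact set, so (i) holds for sufficiently small $\eta_i$.

We prove (ii) by induction on $i$. Regularity is Lemma~\ref{lem:stat}. By
\eqref{eq:split}, $\Theta^i=(1+\Theta-\Pi_H)J+o(1)$, and each of these
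terms is $(\kappa,O(1))$-spread. Since $\kappa_{i-1}=\kappa\delta^{-2}$,
Lemma~\ref{lem:stable} applies.

Let $r_e$ be the rank of $1-\psi(Q)$ on $G_e$. Then $r_e\le\delta^{-2}b_e$,
so $\sum_e\kappa^er_e=O(|F|_\kappa+1)$. By \eqref{eq:lower},
\[
 \rk F^i_a\le\sum_{e>a}(\rk F_e+r_e)\qquad(a\ge1).
\]
This gives the bound on $|F^i|_\kappa$. Finally,
$\Pi_{V^0}=\Pi_{G_1}\Pi_{V^0}+(\Pi_{S_1}-\Pi_{G_1})\Pi_{V^0}$ gives
$\|\Pi_H\Pi_{V^0}\|_\HS\le\|\Pi_G\Pi_{V^0}\|_\HS+\sqrt{m_1}$, and
$\kappa m_1=O(|F|_\kappa+1)$.
\end{proof}

\subsection{Upper bound: choosing the parameters}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\noindent{\bf Step 1: A fixed point.}
For any values of the parameters, let $X$ be the random vector that
Theorem~\ref{thm:zero} assigns to $\Psi=\Psi^{H^L}$ and
$\Psi'=\Psi^{\Theta^L}$. Its moments depend continuously on the parameters.
Both maps are $O(k)$-equivariant, so the law of $X$ is $O(k)$-invariant.
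Hence the law of $X(x)$ is the same for all unit vectors $x\in\R^k$. This
is what allows one operator $\A$ to serve for the whole subspace.

Consider the following new values of the parameters:
\begin{itemize}
\item for $\A$, the terms of order at most $d$ of $\A_{X(x)}$, with $|x|=1$;
\item for $Y^i$, the point $Y^i-\Gamma$, with $\Gamma$ the gradient at
stage $i$;
\item for $c^i$ with $i<L$, the restriction of the constant term $F^L_0$ to
the summand $\bigoplus_eS(V^i)_e$ of $U^{i+1}\subset U^L$;
\item for $c^L$, zero.
\end{itemize}
Replace each by the nearest point of its allowed range. We get a continuous
self-map of a compact convex set. Fix the parameters at a fixed point of
this map. Then all the $Y^i$ are stationary.

\medskip
\noindent{\bf Step 2: The last error is constant.}
We have $\prod_{i=1}^L\kappa_i\ge k\delta^{-L(L+1)}$ and
$L(L+1-2d)\ge L^2/2$. By \eqref{eq:F0} and Lemma~\ref{lem:stage}(ii),
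\[
 |F^L|_{\kappa_L}=O\bigl(N\delta^{L^2/2}+\delta^2\bigr)
 =O(N^{-1/2}+\delta^2)<1 .
\]
So $F^L_e=0$ for $e\ge1$. That is, $F^L$ is a linear functional $\phi$ on
$U^L$.

The same lemma gives
$\|\Pi_{H^L}\Pi_{V^0}\|_\HS^2=O(N\delta^{-2dL})=O(\delta^2n)$. Hence there
is a unit vector $\ell\in V^0$ with $\|\Pi_{H^L}\ell\|=O(\delta)$.

\medskip
\noindent{\bf Step 3: A zero of the test map.}
By Lemmas~\ref{lem:lift} and~\ref{lem:stage}, conditions (a) and (b) of
Theorem~\ref{thm:zero} hold with $C_0=O(1)$. In particular, the
coefficients of $\A_{X(x)}$ of order at most $d$ are $O(1)$, and so less
than $N$. Thus $\A$ agrees with $\A_{X(x)}$ on polynomials of degree at
most $d$.

Fix a unit vector $x_0\in\R^k$. Then
$|\nabla\Psi(0)(\ell\otimes x_0)|=\|\Pi_{H^L}\ell\|=O(\delta)$. The theorem
gives $X_*\in E$ such that
\[
 |X_*|\le M,\qquad|\langle X_*(x_0),\ell\rangle|\ge\tfrac14,\qquad
 (\A\hat h)(X_*(x))=0\quad(h\in H^L,\ |x|=1).
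\]

\medskip
\noindent{\bf Step 4: Descent through the stages.}
Let $v=X_*(x)$ with $|x|=1$. We show by downward induction on $i$ that $v$
solves stage $i$ and that
\begin{equation}\label{eq:ind}\tag{4.6}
 |(F^i\xi)(v)-\phi(\xi)|\le\eta_i|\xi|\qquad(\xi\in U^i).
\end{equation}
For $i=L$ this follows from Steps 2 and 3, as $c^L=0$. Suppose it holds for
some $i\ge1$. Lemma~\ref{lem:stage}(i) gives, with $g=\Pi_{H^{i-1}}s$,
\[
 |(F^{i-1}\xi+\A\hat g)(v)-\phi(\xi,s)|\le\eta_{i-1}|(\xi,s)| .
\]
Taking $s=0$ gives \eqref{eq:ind} for $i-1$. Taking $\xi=0$ shows that the
functional $\phi(0,\cdot)$ has norm at most $\rho_0$. For $i\ge2$ it
therefore equals $c^{i-1}$, by the fixed point property, and the same
inequality says that $v$ solves stage $i-1$. For stage $0$ there is nothing
to check.

\medskip
\noindent{\bf Step 5: Passing to the limit.}
The $V^0$-component of $X_*(x)$ is $Ax$ for a linear map $A:\R^k\to\R^n$
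with $\|A\|\le M$ and $|Ax_0|\ge1/4$. By \eqref{eq:ind} for $i=0$, each of
the functions $f_j(Ax)$ and $|Ax|^2$ is within $\eta_0$ of a constant on
the unit sphere of $\R^k$.

The number $M$ does not depend on $\eta_0$. Letting $\eta_0\to0$ and
passing to a subsequence, we obtain $A\ne0$ for which all these functions
are constant on the sphere. Then $A$ is a positive multiple of an isometric
embedding, and every $f_j$ is round on its image.
\end{proof}

Corollary~\ref{cor:milman} is the case $m=1$ of Theorem~\ref{thm:main} and
Lemma~\ref{lem:lower}.

\end{document}
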